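\documentclass{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[hmargin=2.7cm, vmargin=3cm]{geometry}
\newtheorem*{theo}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newcommand\pr{\noindent\textit{Proof} : }
\newcommand\C{\mathbb{C}}
\newcommand\G{\mathbb{G}}
\renewcommand\P{\mathbb{P}}
\renewcommand\O{\mathscr{O}}
\newcommand\N{\mathscr{N}}
\newcommand\sy{\mathsf{S}}
\newcommand\mo{\smallsetminus}
\newcommand\oo{^{\mathrm{o}}}
\newcommand\Spec{\operatorname{Spec}}
\newcommand\Res{\operatorname{Res}}
\newcommand\Lie{\operatorname{Lie}}
\newcommand\dr{d_{\mathrm{rel}}}

\begin{document}
\title{Commuting symmetric tensors and integrable cotangent bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $X$ be a smooth $n$-dimensional variety whose algebra of symmetric tensors is Poisson commutative, of transcendence degree $n$. We prove that the resulting Hamiltonian system on $T^*X$ is always algebraically completely integrable: its general fiber is a commutative algebraic group $G$ with a subset of codimension $\geq 2$ removed. If $G$ is semi-abelian, the algebra is finitely generated and the nilpotent cone is Lagrangian; if moreover $X$ is simply connected, the algebra is polynomial. If $X$ is projective and $G$ abelian, an \'etale cover of $X$ is the product of an abelian variety and a log Fano manifold, and the log Fano manifolds which occur form a bounded family in each dimension.
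\end{abstract}
\maketitle

\section{Introduction}
Let $X$ be a smooth complex variety of dimension $n$. The algebra of symmetric tensors $S(X):=H^0(X,\sy^{\bullet}T_X)$ is the ring of functions of the symplectic variety $T^*X$, so it carries a Poisson bracket. Let us say that $X$ is \emph{integrable} if this bracket vanishes and $S(X)$ has transcendence degree $n$. We do not assume that $S(X)$ is finitely generated; the general fiber of the map $\Phi:T^*X\rightarrow\Spec S(X)$ makes sense nevertheless (\ref{parta}).

\begin{theo}
Let $X$ be an integrable variety of dimension $n$.

\emph{a)} The general fiber of $\Phi$ is isomorphic to $G\mo Z$, with $G$ a connected commutative algebraic group and $Z$ closed of codimension $\geq 2$. The Hamiltonian vector fields of the elements of $S(X)$ are translation invariant on $G$.

\emph{b)} Suppose that $G$ is semi-abelian. Then $S(X)$ is finitely generated, $\Phi$ is surjective with fibers of pure dimension $n$, and $\Phi^{-1}(0)$ is Lagrangian. After replacing $X$ by a finite \'etale cover, $S(X)$ is a polynomial algebra on $n$ homogeneous generators, whose degrees $d$ satisfy $\varphi(d)\leq 2n$ \emph{(}$\varphi$ is Euler's function\emph{)}.

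\emph{c)} Suppose that $X$ is projective and that $G$ is an abelian variety. Then a finite \'etale cover of $X$ is the product of an abelian variety and a simply connected log Fano manifold $Y$. For given $n$, the manifolds $Y$ obtained in this way form a bounded family.
\end{theo}

\subsection{Comments}
1) Beauville, Etesse, H\"oring, Liu and Voisin proved in \cite{BEHLV} that for a smooth intersection of two quadrics, $S(X)$ is polynomial, $\Phi$ is Lagrangian, and, if $X$ is general, the general fiber is an abelian variety up to codimension 2. They point out that this behaviour is exceptional and lacks a conceptual explanation. Their example has since been related to Hitchin systems \cite{BHL,H2}.

The Theorem provides an explanation which uses neither equations nor a modular interpretation. Commutativity forces the fibers to be groups, and abelian fibers force $S(X)$ to be polynomial when $X$ is simply connected. The situation is indeed exceptional: in each dimension it occurs for only finitely many deformation types of simply connected projective manifolds. Part a) also removes the generality assumption of \cite{BEHLV}, since the fibers are not uniruled by Proposition 4.1 of that paper.

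\smallskip
2) Suppose that $T^*X$ has a dominant morphism to an affine variety of dimension $n$, whose general fiber is an abelian variety with a subset of codimension $\geq 2$ removed. On such a fiber functions are constant and the Liouville form is closed, so $X$ is integrable with $G$ abelian. This covers the Hitchin fibration \cite{H1} and the variants for which $S(X)$ is computed in \cite{BL}. In these examples the base is a vector space by construction, and the Lagrangian property of the nilpotent cone is a theorem of Laumon, Faltings and Ginzburg \cite{L,F,G}, proved in terms of bundles. For compact hyperk\"ahler manifolds, the analogues of b) are the equidimensionality theorem of \cite{M} and the identification of the base with $\P^n$ \cite{Hw,OAI}. Our map $\Phi$ is usually not proper, and this is the main difficulty.

\smallskip
3) The hypothesis in b) cannot be dropped. Let $G$ be the universal vector extension of an abelian variety of dimension $g\geq 2$, and $X$ its completion to a $\P^g$-bundle. Since $\O(G)=\C$ we have $S(X)=\sy^{\bullet}\Lie G$. The vector subgroup fixes the divisor at infinity pointwise, so $\dim\Phi^{-1}(0)\geq n+g-1>n$.

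\smallskip
4) We use the recent solution of a conjecture of Gurjar and Koll\'ar, recalled in \ref{poly}. It is needed only for the last sentence of b) and for c).

\subsection{Strategy}
Part a) holds for arbitrary symplectic varieties, and comes from a non-compact version of Wang's theorem on parallelizable manifolds \cite{W} (\S\,\ref{fibers}). For b) we view the fibers as spectral covers of $X$, as Donagi and Pantev do for the Hitchin system \cite{DP} (\S\,\ref{spectral}). The coefficients of their equation are rational functions on $T^*X$, and b) follows once we know that they are regular (\S\,\ref{algebra}). This is the central point; we prove it with N\'eron models in \S\,\ref{neron}. For c) we study the resultant of the generators of $S(X)$ (\S\,\ref{projective}).

\subsection{Notations}
Varieties and algebraic groups are irreducible. An open subset is \emph{big} if its complement has codimension $\geq 2$. We put $M:=T^*X$, $S:=S(X)$, and denote by $K$ the fraction field of $S$, by $\theta$ the Liouville form, and by $\omega=d\theta$ the symplectic form. The Hamiltonian vector field of a function $H$ is $\xi_H$. A projective manifold $Y$ is \emph{log Fano} if $-(K_Y+\Delta)$ is ample for some klt pair $(Y,\Delta)$.

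\section{Fibers of $\Phi$}\label{fibers}
\subsection{Varieties with only constant functions}
In this subsection $Y$ is a smooth variety with $\O(Y)=\C$.

\begin{prop}\label{wang}
Assume that $T_Y$ is trivialized by commuting vector fields. Then $Y$ is a big open subset of a commutative algebraic group, on which these vector fields are invariant.
\end{prop}

We need two lemmas. The first one is known \cite{FW}.

\begin{lem}\label{closed}
Every closed regular $1$-form $\beta$ on $Y$ is the pull back of an invariant form by a morphism to a commutative algebraic group.
\end{lem}
\pr Let $A$ be the Albanese variety of a smooth compactification of $Y$. Logarithmic forms come from the quasi-Albanese variety of $Y$. Subtracting one of them, we may assume by Hodge theory that the class of $\beta$ comes from $H^1(A,\C)$. Let $0\rightarrow V\rightarrow E\rightarrow A\rightarrow 0$ be the universal vector extension. Every class in $H^1(A,\C)$ is represented by an invariant form $e$ on $E$, so for a suitable $e$ we have $e-\beta=dh$ on $Y\times_AE$, with $h$ regular.

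If $e_{|V}=0$, then $h$ comes from $Y$, hence is constant, and $\beta$ comes from $A$. Otherwise $h=0$ defines a section of the $\G_a$-torsor $Y\times_AE'\rightarrow Y$, where $E':=E/\ker (e_{|V})$. This is a morphism $Y\rightarrow E'$ which pulls back $e$ to $\beta$.\qed

\begin{lem}\label{etale}
Let $u:Y\rightarrow G$ be an \'etale morphism to a commutative algebraic group. Then $u$ is an open embedding with big image, followed by an isogeny.
\end{lem}
\pr Line bundles on $G$ come from its abelian quotient, so the theorem of the square holds on $G$. If $D\subset G$ is a prime divisor, the relation $t_g^*D+t_{-g}^*D\sim 2D$ gives a nonconstant function on $G\mo D$. Therefore $u(Y)$ is big. We may assume that $u$ factors through no nontrivial isogeny, and we must prove $\deg u=1$. Recall that connected finite \'etale covers of $G$ are isogenies. We use induction on $\dim G$.

Suppose that $G$ is an abelian variety. A smooth compactification of $Y$ has an effective canonical divisor supported on the boundary, so its Kodaira dimension is $0$. By \cite[Theorem 4]{K}, the normalization of $G$ in $\C(Y)$ is then \'etale over $G$, and $\deg u=1$.

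Otherwise $G$ contains a subgroup $H$ isomorphic to $\G_a$ or $\G_m$. Let $G':=G/H$, and let $T\rightarrow G'$ be the normalization of $G'$ in the algebraic closure of $\C(G')$ in $\C(Y)$. The smooth morphism $f:Y\rightarrow G'$ factors through $T$. Its local analytic sections show that the image of $Y$ in $T$ is open and \'etale over $G'$. This image has only constant functions, so by induction $T\rightarrow G'$ is an isogeny. As $u$ factors through $G\times_{G'}T$, we get $T=G'$. Thus the general fiber $C$ of $f$ is an irreducible curve. It has an \'etale map to $H$, which is surjective because $u(Y)$ is big.

Suppose that $C$ is of log general type. Extend $f$ to a morphism of projective manifolds $\bar Y\rightarrow\bar G'$, with $D:=\bar Y\mo Y$ a simple normal crossing divisor. Since $K_{\bar Y}+D$ is big on the general fiber, the subadditivity theorem of \cite[\S\,9]{KP} gives
\[\kappa(K_{\bar Y/\bar G'}+D)\geq\dim\bar Y-\dim\bar G'=1\,.\]
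But this line bundle is trivial on $Y$, which contradicts $\O(Y)=\C$.

So $C$ is $\C$ or $\C^*$, and $C\rightarrow H$ is either an isomorphism or a power map of $\G_m$. In the second case the two points at infinity of the generic fiber are rational over $\C(G')$, as they lie over $0$ and $\infty$, so $\C(Y)/\C(G)$ is a cyclic extension. Every divisor of $G$ meets $u(Y)$, hence this Galois extension is unramified in codimension 1. By purity it is given by an isogeny, so it is trivial.\qed

\medskip
\noindent\textit{Proof of Proposition \ref{wang}} : The $1$-forms dual to our vector fields are closed, and form a basis of $H^0(Y,\Omega^1_Y)$. By Lemma \ref{closed} they are pulled back from invariant forms by a morphism $u$ from $Y$ to a commutative group $G_1$. Then $u$ is an immersion. The subspace $du(T_yY)\subset\Lie G_1$ is the annihilator of the invariant forms killed by $u^*$, so it does not depend on $y$. Hence the stabilizer of $\overline{u(Y)}$ has dimension $\dim Y$, that is, $\overline{u(Y)}$ is a coset of an algebraic subgroup. We conclude by Lemma \ref{etale}.\qed

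\subsection{Proof of part a) of the Theorem}\label{parta}
For the moment let $M$ be any smooth symplectic variety of dimension $2n$, and $K$ the fraction field of $\O(M)$. Choose a finitely generated subalgebra $S'\subset\O(M)$ with fraction field $K$. By the generic fiber $F$, and by the general fiber, we mean those of $M\rightarrow\Spec S'$; they do not depend on $S'$. The following statement contains a).

\begin{prop}
Assume that $\O(M)$ contains $n$ algebraically independent commuting functions $H_1,\ldots,H_n$. Then $F_{\bar K}$ is a big open subset of a commutative algebraic group, and all its vector fields are invariant.
\end{prop}
\pr We have $\O(F)=\O(M)\otimes_{S'}K=K$. So $F_{\bar K}$ is smooth and connected, with only constant functions. The $dH_i$ are independent along $F$, and their common kernel is spanned by the $\xi_{H_i}$. Hence $T_F$ consists of the vectors $\sum c_i\xi_{H_i}$ such that $\sum c_i\{H_i,f\}=0$ for all $f\in\O(M)$. These linear equations have their coefficients in $K$. Thus $T_F$ is trivialized by $K$-linear combinations of the $\xi_{H_i}$, which commute since they annihilate $K$. As $\bar K$ is abstractly isomorphic to $\C$, Proposition \ref{wang} applies.\qed

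\medskip
Let us return to $M=T^*X$, with $X$ integrable. By Weil's extension theorem the completion of $F_{\bar K}$ to a group variety is unique; it descends to a torsor under a commutative $K$-group $G$. Take $S'$ graded and invert a homogeneous element. We obtain a smooth affine variety $B\oo$ with function field $K$, an open subset $M\oo\subset M$, and a smooth surjective $\C^*$-equivariant morphism $M\oo\rightarrow B\oo$. Its fibers $F_b$ are closed in $M$, and are big open subsets of torsors under groups $G_b$.

If $X'\rightarrow X$ is a finite \'etale cover, $S(X')$ is integral over $S$. Hence $X'$ is integrable, and its groups are isogenous to those of $X$.

\section{The spectral cover}\label{spectral}
\emph{From now on $X$ is integrable and $G$ is semi-abelian.} We shrink $B\oo$ so that all the $G_b$ are semi-abelian.

\subsection{Logarithmic order}\label{log}
Let $L$ be a function field over $\C$. Our valuations $w$ of $L$ have values in $\mathbb{Q}$, and are divisorial or trivial; this class is stable under restriction and finite extension. Let $\Omega_w\subset\Omega^1_L$ be the $\O_w$-module generated by the forms $df/f$. If $w$ is divisorial it has a basis $dt/t,ds_2,ds_3,\ldots$, where $t$ is a uniformizer and the $s_j$ lift a transcendence basis of the residue field. This lattice and its dual define the order $w(\tau)$ of any rational tensor $\tau$, covariant or contravariant. On $\sy^{\bullet}\Omega^1_L$ this order is a valuation. The \emph{residue} $df/f\mapsto w(f)$ extends to a ring homomorphism from $\sy^{\bullet}\Omega_w$ to the residue field. We will use three standard facts.

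\smallskip
(i) If $w_0$ is the restriction of $w$ to a subfield $L_0$, then $\Omega_{w_0}\otimes\O_w$ is a direct summand of $\Omega_w$, with equality if $L/L_0$ is finite. So pull back preserves orders and residues.

(ii) An invariant $1$-form on a semi-abelian variety has order $\geq 0$ for every $w$. On an abelian variety its residue is zero.

(iii) If a $1$-form is regular at the center of $w$ and has order $>0$, its restriction to the center vanishes.

\subsection{The fibers at infinity}
\begin{prop}\label{finite}
After shrinking $B\oo$, there is a nonempty affine open subset $U\subset X$ such that $T^*U\cap M\oo\rightarrow U\times B\oo$ is finite and surjective.
\end{prop}
\pr Let $\bar M\rightarrow X$ be the projective completion of $M$, with divisor at infinity $\P T^*X$. Normalize the closure of $M\oo$ in $\bar M\times B\oo$. The complement of $M\oo$ in this variety is the inverse image of $\P T^*X$, a union of $\C^*$-stable prime divisors. We may assume that each of them dominates $B\oo$. It is enough to show that none dominates $X$: away from their images our map will be proper and affine, between varieties of dimension $2n$.

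Let $w$ be the valuation of such a divisor $\Gamma$; it is trivial on $K$. Choose a basis $dt/t,ds_2,\ldots,ds_n$, $dH_1,\ldots,dH_n$ of $\Omega_w$ with $H_i\in K$. Since the fibers are Lagrangian,
\[\omega=\sum dH_i\wedge\alpha_i+\sum_{i<j}f_{ij}\,dH_i\wedge dH_j\,,\]
where the $\alpha_i$ are combinations of $dt/t$ and the $ds_j$. On the fibers they are invariant forms, so $w(\alpha_i)\geq 0$ by (ii). The coefficient of $\frac{dt}{t}\wedge dH_i\wedge dH_j$ in $d\omega=0$ shows that $t\,\partial f_{ij}/\partial t\in\O_w$, whence $f_{ij}\in\O_w$. Thus $w(\omega)\geq 0$. The form $\theta$ is the contraction of $\omega$ with the Euler vector field, which is tangent to $\Gamma$; so $w(\theta)\geq 0$.

Now if $z$ is a local equation of $\P T^*X$ in $\bar M$, the form $z\theta$ is regular and induces the contact form of $\P T^*X$. As $w(z\theta)>0$, (iii) shows that the image of $\Gamma$ in $\P T^*X$ is isotropic. So its dimension is at most $n-1$.\qed

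\subsection{The characteristic equation}
Each $F_b$ dominates $X$; in particular $\O(X)=\C$. We take $U$ small enough to have \'etale coordinates $x_i$, and write $\theta=\sum p_i\,dx_i$. The map of Proposition \ref{finite} is flat, say of degree $m$. Over $U$ the fiber $F_b$ is thus the graph of an $m$-valued $1$-form. Taking elementary symmetric functions of its branches, we get an identity of symmetric differentials
\begin{equation}\label{char}
\theta^m+\sigma_1\theta^{m-1}+\cdots+\sigma_m=0\,,\qquad \sigma_k\in \O(B\oo)\otimes H^0(U,\sy^k\Omega^1_U)\,.
\end{equation}
Let $(\tau_{kj})_j$ be a basis of the vector space spanned by the $\sigma_k(b)$ for $b\in B\oo$, and write
\[\sigma_k=\sum_j r_{kj}\,\tau_{kj}\,,\qquad r_{kj}\in K\,.\]
Since $F_{\lambda b}=\lambda F_b$, the function $r_{kj}$ is homogeneous of degree $k$. Applying (i) and (ii) to the branches of $\theta_{|F_b}$, on a Galois closure of $F_b\rightarrow X$, we obtain for every valuation $w$ of $\C(X)$:
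\begin{equation}\label{tau}
w(\tau_{kj})\geq 0\,,\quad\mbox{and $\tau_{kj}$ has residue $0$ if $G$ is abelian.}
\end{equation}

\begin{lem}\label{nil}
Let $w$ be a valuation of $\C(M)$ such that $w(\{f,g\})\geq w(f)+w(g)$ for all $f,g$. Then $w(H)\leq 0$ for every nonzero homogeneous $H\in S$.
\end{lem}
\pr Let $k$ be the degree of $H$, and $w_0$ the restriction of $w$ to $\C(X)$. For $f_1,\ldots,f_k\in\C(X)^*$ we have
\[\{f_1,\{\ldots\{f_k,H\}\ldots\}\}=\pm k!\,\langle H,df_1\cdots df_k\rangle\,.\]
Hence the order $w_0(H)$ of $H$, viewed as a tensor on $X$, is at least $w(H)$. Take $b$ general and extend $w_0$ to $\C(F_b)$. On $F_b$ the function $\langle H,\theta^k\rangle$ is a nonzero constant, while $w_0(\theta)\geq 0$ by (ii). Therefore $w_0(H)\leq 0$.\qed

\section{The algebra of symmetric tensors}\label{algebra}
\begin{prop}\label{regular}
The functions $r_{kj}$ belong to $S$.
\end{prop}
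This will be established in \S\,\ref{neron}. Here we deduce from it part b) of the Theorem, except for the bound on the degrees (\ref{degrees}).

\subsection{Finite generation}\label{fg}
Let $R\subset S$ be the graded subalgebra generated by the $r_{kj}$, and let $x\in U$. Evaluating (\ref{char}) on $\partial/\partial x_i$, we see that the coordinates $p_i$ of $T^*_xX$ are integral over $R$. So $\O(T^*_xX)$ is a finite $R$-module. The restriction $S\rightarrow\O(T^*_xX)$ is injective by Proposition \ref{finite}. Thus $S$ is finite over $R$, and in particular finitely generated. The variety $B:=\Spec S$ is a normal cone with vertex $0$, and $\Phi$ induces a \emph{finite surjective} morphism $T^*_xX\rightarrow B$.

\subsection{The nilpotent cone}
Let $w$ be the order of vanishing along a component $Z$ of $\Phi^{-1}(0)$. Then $w(r_{kj})>0$, so $w(\sigma_k)>0$ by (\ref{tau}), and $w(\theta)>0$ by (\ref{char}). By (iii), $\theta$ vanishes on $Z$. Since $\dim Z\geq n$, $Z$ is Lagrangian.

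The set of points of $M$ at which the fiber of $\Phi$ has dimension $>n$ is closed and $\C^*$-stable. It does not meet the zero section, so it is empty.

\subsection{Polynomiality}\label{poly}
We use the following theorem \cite{Q1,Q2}: \emph{a normal complex variety which is the image of a smooth variety by a finite morphism has quotient singularities}. By \ref{fg}, the germ $(B,0)$ is therefore isomorphic to $(\C^n/\Gamma,0)$, for a finite group $\Gamma$ acting freely in codimension 1. Using the contracting action of $\C^*$ we get $\pi_1(B_{\mathrm{reg}})=\Gamma$. The corresponding normal finite cover $B'\rightarrow B$ is a cone which is smooth at its vertex, so $\O(B')$ is a polynomial algebra.

Since $\Phi$ is equidimensional, $\Phi^{-1}(B_{\mathrm{reg}})$ is big in $M$, and its fundamental group is $\pi_1(X)$. The general fiber being connected, $\pi_1(X)\rightarrow\Gamma$ is surjective. Let $X'\rightarrow X$ be the associated \'etale cover. Then $\Phi$ lifts to a $\Gamma$-equivariant morphism $T^*X'\rightarrow B'$. The algebras $\O(B')\subset S(X')$ both have $S$ as ring of $\Gamma$-invariants, and $\Gamma$ acts faithfully on the first one. So they have the same fraction field, and since $\O(B')$ is normal they are equal. Thus $S(X')$ is a graded polynomial algebra.

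\section{Proof of Proposition \ref{regular}}\label{neron}
\subsection{N\'eron models}
Let $K_1$ be a function field with a divisorial valuation $v$ and a morphism $\Spec K_1\rightarrow B\oo$. Let $F$ be the corresponding fiber and $L$ its function field. After a finite extension of $K_1$, $F$ is a big open subset of a semi-abelian variety with semi-abelian reduction at $v$. Let $\N$ be its N\'eron model, locally of finite type over $\O_v$ \cite[Chapter 10]{BLR}. The identity component of $\N$ commutes with further extensions. The invariant relative forms on $\N$ are a lattice in the space of invariant forms of $F$, and this defines the order $v(\gamma)$ of such a form $\gamma$.

Let $u$ be a divisorial valuation of $L$ extending $v$. By Abhyankar's lemma, its ramification index becomes 1 after a finite extension of $K_1$. N\'eron models commute with base change of ramification index 1 \cite[10.1, Proposition 3]{BLR}, so the generic point of $F$ extends to an $\O_u$-point of $\N$. In other words, \emph{$u$ has a center on $\N$}.

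\begin{lem}\label{order}
$v(\theta_{|F})=\min_{k,j}v(r_{kj})/k$.
\end{lem}
\pr Let $\mu$ be this minimum. Along a component of the special fiber of $\N$, $\sigma_k$ has order $\geq k\mu$ by (\ref{tau}). Restricting (\ref{char}) to $F$ gives $v(\theta_{|F})\geq\mu$.

Conversely, extend $v$ to $K_1\otimes\C(X)$ by the Gauss valuation, trivial on $\C(X)$. The $\tau_{kj}$ being linearly independent, $\sigma_k$ has order $\min_jv(r_{kj})$. So for some extension $u$ of this valuation to $L$, one of the $p_i$ has order $\leq\mu$. We may assume that $u$ has a center on $\N$. Then the invariant forms on $\N$ are combinations of the $dx_i$ with coefficients in $\O_u$, hence $v(\theta_{|F})\leq\mu$.\qed

\medskip
We denote by $\dr$ the differential of $L$ over $K_1$. Let $w$ be the order of vanishing, for functions and relative forms, along a geometrically connected component $\N_0$ of the special fiber.

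\begin{lem}\label{exact}
For $\gamma$ invariant and $g\in L$, we have $v(\gamma)\geq w(\gamma+\dr g)$.
\end{lem}
\pr Otherwise $\gamma$ and $-\dr g$ have the same order $l$ and the same leading term. If $w(g)<l$, the leading term of $g$ is constant on $\N_0$, and we can increase $w(g)$ by subtracting an element of $K_1$. So we may assume $w(g)\geq l$. Then the leading term of $\gamma$ is a nonzero exact invariant form on a semi-abelian variety, which is impossible.\qed

\subsection{Absence of poles}
Suppose that some $r_{kj}$ has a pole along a prime divisor $D\subset M$. Then $D$ is $\C^*$-stable, and its valuation $u$ induces a nontrivial valuation $v$ of $K$. Since $K$ is the fraction field of $S$, the ideal of $D$ in $S$ is nonzero. Hence \emph{$v(H)>0$ for some nonzero homogeneous $H\in S$}. We will extend $v$ to a valuation which contradicts Lemma \ref{nil}.

Choose $s_2,\ldots,s_n\in K$ lifting a transcendence basis of the residue field of $v$. Pass to a finite extension $K_1$ of $K$, and extend $v$ and $u$ compatibly, so that $u$ has a center on a geometrically connected component $\N_0$ as above. Let $w$ be the valuation of $\N_0$, and $\O_{\N,u}$ the local ring of $\N$ at the center of $u$. Let $t\in K_1$ be a uniformizer; we normalize the valuations by $v(t)=u(t)=w(t)=1$. Put
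\[\varepsilon_1=dt/t\,,\qquad \varepsilon_j=ds_j\quad (j\geq 2)\,,\]
and let $(\partial_j)$ be the dual basis of derivations of $K_1$. The vector fields $\eta_1:=\xi_t/t$ and $\eta_j:=\xi_{s_j}$ form a basis of the invariant vector fields on $F$. Finally let $(\alpha_i)$ be a basis of the invariant relative forms on $\N$, and $(\zeta_i)$ the dual basis. We lift $\alpha_i$ to an absolute form $\tilde\alpha_i$ over $\O_{\N,u}$. Since $\alpha_i$ is relatively closed,
\begin{equation}\label{nu}
d\tilde\alpha_i=\sum_j\varepsilon_j\wedge\nu_{ij}\,,\quad\mbox{with $\nu_{ij}$ regular and $\nu_{i1}$ divisible by $t$.}
\end{equation}

\smallskip
\emph{Step} 1: \emph{$\eta_2,\ldots,\eta_n$ are regular on $\N$.} For $j\geq 2$ the field $\xi_{s_j}$ is regular along $D$. It annihilates $H$, which vanishes on $D$, so it is tangent to $D$. Thus $u(\eta_j)\geq 0$. As $u(\tilde\alpha_i)\geq 0$, the elements $\alpha_i(\eta_j)$ of $K_1$ lie in $\O_v$.

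\smallskip
\emph{Step} 2: \emph{$\eta_1$ is regular on $\N$.} Here we use the pole of $r_{kj}$. Write
\[\theta=\sum a_i\tilde\alpha_i+\sum g_j\varepsilon_j\,,\qquad a_i\in K_1\,,\ g_j\in L\,.\]
By Lemma \ref{order}, $\min v(a_i)=-c$ with $c>0$. Modulo the $\varepsilon_j\wedge\varepsilon_l$ we have $\omega=\sum\varepsilon_j\wedge\gamma_j$, where $(\gamma_j)$ is, up to sign, the basis of invariant forms dual to $(\eta_j)$. The relation $\omega=d\theta$ gives on $F$
\[\gamma_j-\sum_i(\partial_ja_i)\,\alpha_i+\dr g_j=\sum_ia_i\,\nu_{ij}\,.\]
By (\ref{nu}) and Lemma \ref{exact}, the invariant form $\gamma_j-\sum(\partial_ja_i)\alpha_i$ has order $\geq -c$, and order $>-c$ if $j=1$. Hence $v(\gamma_j)\geq -c$ for all $j$. Moreover $\partial_1$ multiplies terms of order $-c$ by $-c\neq 0$, so $v(\gamma_1)=-c$.

Choose $i$ with $v(\gamma_1(\zeta_i))=-c$, and divide the relation $\pm\zeta_i=\sum_j\gamma_j(\zeta_i)\,\eta_j$ by $\gamma_1(\zeta_i)$. This expresses $\eta_1$ as a combination of $\zeta_i,\eta_2,\ldots,\eta_n$ with coefficients in $\O_v$.

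\smallskip
\emph{Step} 3: \emph{the bracket at $w$.} Put $\beta_i:=\sum_j\gamma_j(\zeta_i)\,\varepsilon_j\in\Omega^1_{K_1}$, so that
\[\omega=\sum\beta_i\wedge\tilde\alpha_i+\sum_{i<j}f_{ij}\,\beta_i\wedge\beta_j\,.\]
We have $\varepsilon_j=\pm\sum_i\alpha_i(\eta_j)\beta_i$. So by Steps 1 and 2, the lattice $P:=\bigoplus\O_v\,\beta_i$ contains $\Omega_v$. We claim that $w(f_{ij})\geq 0$. This results from three observations.

$\bullet$ Since $F$ is big in the generic fiber of $\N$, the form $\omega$ is regular on that fiber. So $f_{ij}\in\O_{\N,u}[1/t]$.

$\bullet$ By (i), $P\otimes\O_u$ is a direct summand of the lattice $Q:=\Omega_u+P\otimes\O_u$. Both $\omega$, which is regular along $D$, and the $\beta_i\wedge\tilde\alpha_i$ belong to $\bigwedge^2Q$. So $u(f_{ij})\geq 0$.

$\bullet$ Consider in $d\omega=0$ the relative $1$-form which is the coefficient of $\beta_i\wedge\beta_j$. The terms $d\beta_l\wedge\tilde\alpha_l$ contribute an invariant form $\gamma$. The terms $\beta_l\wedge d\tilde\alpha_l$ contribute a form of order $\geq 0$, by (\ref{nu}) and the inclusion $\Omega_v\subset P$. The only other contribution is $\dr f_{ij}$. Thus $w(\gamma+\dr f_{ij})\geq 0$, and Lemma \ref{exact} gives $w(\dr f_{ij})\geq 0$.

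Suppose that $w(f_{ij})=-l<0$. By the first point $t^lf_{ij}$ lies in $\O_{\N,u}$. By the third its restriction to $\N_0$ is a nonzero constant, so it is a unit. Then $u(f_{ij})=-l$, contrary to the second point. This proves the claim.

Therefore the matrix of $\omega$ in the basis $(\beta_i,\tilde\alpha_i)$ is invertible over $\O_w$. The Poisson bivector thus takes values in $\O_w$ on the lattice spanned by this basis, which contains $\Omega_w$. This means that $w(\{f,g\})\geq w(f)+w(g)$ for all $f,g\in L$. But $w(H)=v(H)>0$, and this contradicts Lemma \ref{nil}.\qed

\subsection{The degrees of the generators}\label{degrees}
Suppose $S=\C[H_1,\ldots,H_n]$, with $H_i$ homogeneous of degree $d_i$. Let us prove $\varphi(d_1)\leq 2n$. The idea of reading the degrees on an automorphism of a fiber is familiar in Seiberg--Witten theory, see \cite{CC}.

Let $\lambda$ be a primitive $d_1$-th root of unity. For general $c_i\in\C$, the curve $b(t)=(1,c_2t^{d_2},\ldots,c_nt^{d_n})$ meets $B\oo$, and $b(\lambda t)=\lambda\cdot b(t)$. So the homothety of ratio $\lambda$ acts semi-linearly on the fiber $F$ over $\C(t)$, and multiplies $\theta$ by $\lambda$. Extend this action to a field $\C((t^{1/e}))$ over which the reduction $G_0$ is semi-abelian. Its linear part induces an automorphism of $G_0$.

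The $r_{kj}$ do not all vanish at $b(0)\neq 0$, since $S$ is finite over $R$. By Lemma \ref{order}, $\theta_{|F}$ reduces to a nonzero invariant form on $G_0$. Hence $\lambda$ is an eigenvalue of an automorphism of $H^1(G_0,\mathbb{Q})$, a space of dimension $\leq 2n$. This completes the proof of b).\qed

\section{The projective case}\label{projective}
In this section $X$ is projective and $G$ is abelian. Until \ref{partc} we assume $S=\C[H_1,\ldots,H_n]$, and we put $N:=d_1\cdots d_n$.

\subsection{The resultant}
The resultant of the forms $H_1,\ldots,H_n$ on the cotangent spaces is a section $\rho$ of $(\det T_X)^{\otimes N}$, nonzero by \ref{fg}. Its divisor $W\in|-NK_X|$ is supported on the points $x$ such that $T^*_xX$ meets $\Phi^{-1}(0)$ outside the origin; for moduli of bundles this is the wobbly locus of \cite{DP}.

\begin{prop}\label{klt}
The pair $(X,\frac1NW)$ is klt.
\end{prop}
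\pr Let $w$ be a divisorial valuation of $\C(X)$. The order $w(dx_1\wedge\cdots\wedge dx_n)$, for coordinates at the center of $w$, is the log discrepancy of $w$ over $X$. So the log discrepancy of our pair is $-w(\rho)/N$, and we have to show $w(\rho)<0$. The argument is an algebraic counterpart of the relation between resultants and transfinite diameter \cite{DR}.

Extend $w$ to an algebraic closure of $\C(X)$. For a nonzero covector $p$ over this field, put
\[\mu(p):=\min_i\, w(H_i(p))/d_i\,.\]
Then $w(r_{kj}(p))\geq k\mu(p)$, so (\ref{char}) and (\ref{tau}) give $\mu(p)\leq w(p)$. For $p=dt/t$ the inequality is strict. Indeed, if $\mu(p)=0$ we can take residues in (\ref{char}), and (\ref{tau}) shows that $p$ has residue $0$, which is false.

Let $y_1,\ldots,y_n$ be the coordinates of a covector in the basis $dt/t,ds_2,\ldots,ds_n$ of $\Omega_w$. Choose successively general $\C$-linear combinations $Q_1,\ldots,Q_n$ of the forms $H_i^{N/d_i}$, and put
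\[\rho_j:=\Res(Q_1,\ldots,Q_j,y_{j+1}^N,\ldots,y_n^N)\,.\]
We have $\rho_0=1$, and $\rho_n$ is a constant multiple of a positive power of $\rho$, written in this basis. If $\rho_{j-1}\neq 0$, the $n-1$ forms common to $\rho_{j-1}$ and $\rho_j$ have finitely many projective zeros $p$. Poisson's formula gives
\[\rho_j/\rho_{j-1}=\prod_p Q_j(p)/y_j(p)^N\,,\]
the zeros being counted with multiplicity. As $Q_j$ is general, $w(Q_j(p))=N\mu(p)\leq Nw(y_j(p))$ at each of them. Hence $w(\rho_j)\leq w(\rho_{j-1})$. For $j=1$ the only zero is $dt/t$, so $w(\rho_1)<0$.\qed

\subsection{The anticanonical class}
\begin{prop}\label{big}
If $X$ is simply connected, $-K_X$ is big.
\end{prop}
\pr We now put $U:=X\mo W$, and suppose that $\O(U)$ has transcendence degree $n-r<n$. We will construct a nonzero vector field on $X$.

The map $T^*U\rightarrow U\times B$ is finite, so $F^U_b:=F_b\cap T^*U$ is finite over $U$. For $b$ general it is an open subset of the abelian variety $G_b$. The divisorial part of its complement is the pull back of an ample divisor on a quotient $G_b/A_b$, with $A_b$ an abelian subvariety. So the fraction field of $\O(F^U_b)$ is $\C(G_b/A_b)$. As $\O(F_b^U)$ is integral over $\O(U)$, we have $\dim A_b=r$. Note also that the branch locus of $F^U_b\rightarrow U$ is the zero set of a function on $U$, because $K_U$ is torsion and $K_{F_b}$ is trivial.

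Fix a general point $b_0$ and a nonzero element $\xi$ of $\Lie A_{b_0}$. It defines a multivalued vector field on $X$. Let $b$ be general, and let $V$ be the normalization of any component of $F^U_{b_0}\times_UF^U_b$ dominating $U$. A component of a general level set of $\O(U)$ in $V$ avoids the branch loci. It is therefore a finite \'etale cover of a big open subset in a coset of $A_{b_0}$, and likewise for $A_b$. So it is a big open subset of an abelian variety isogenous to both. The resulting isomorphism $\Lie A_{b_0}\cong\Lie A_b$ respects the rational structures, hence does not vary with the level set. Thus every branch of $\xi$ lifts to an invariant vector field on $G_b$.

The branches of $\xi$, viewed as algebraic functions $\theta(\xi)$ on $M$, are therefore constant along the general fibers of $\Phi$. They are also integral over $\O(T^*U)$. Their symmetric functions lie in $K\cap\O(T^*U)$, which equals $S$ because $T^*U\rightarrow B$ is flat and surjective. Let $q:\tilde X\rightarrow X$ be the smallest normal Galois cover on which the branches are defined. We have shown that they are regular sections of $q^*T_X$.

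We claim that $q$ is \'etale. Otherwise it is branched along a prime divisor $Z$. The inertia group then has an eigenvector $\xi'\neq0$ with nontrivial character in the span of the branches, and $\xi'$ vanishes along the corresponding divisor of $\tilde X$. For $b$ general, extend the valuation of this divisor to a valuation $w$ of a compositum of $\C(\tilde X)$ and $\C(F_b)$. There $\xi'$ is an invariant vector field of $G_b$, and $\theta(\xi')$ is a nonzero constant. This has two consequences.

$\bullet$ The form $\theta$ has a pole at $w$ as a section of $T^*X$. So the center of $w$ on $G_b$ lies outside $F_b$, and has codimension $\geq 2$.

$\bullet$ We have $w(\xi')\leq 0$, since $w(\theta)\geq 0$. As $\xi'$ vanishes over $Z$, the line field which it spans must be transverse to $Z$. Its lift is then transverse to the divisor $E$ of $w$.

Take linear coordinates $z_i$ on $G_b$ with $\xi'=\partial/\partial z_1$. Near a general point of $E$, the functions $z_2,\ldots,z_n$ are independent first integrals of a foliation by curves transverse to $E$. So they remain independent on $E$, and the center of $w$ has dimension $n-1$. This contradiction proves the claim.

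Since $X$ is simply connected, $\xi$ is a global vector field and $\operatorname{Aut}^0(X)$ is a linear group. Thus $\G_a$ or $\G_m$ acts nontrivially on $X$. The Hamiltonian of this action commutes with $S$, so the group acts nontrivially on a general $F_b$. This is impossible for an open subset of an abelian variety.\qed

\subsection{Proof of part c) of the Theorem}\label{partc}
By b) we may assume that $S$ is polynomial, so that $(X,\frac1NW)$ is a klt pair with numerically trivial log canonical class. By the decomposition theorem for such pairs \cite{MW}, a finite \'etale cover of $X$ is the product of a rationally connected manifold and a manifold with trivial canonical bundle. Applying \cite{B} to the second factor, we get a finite \'etale cover $A\times Y$, with $A$ abelian and $Y$ simply connected.

We have $S(A\times Y)=S(A)\otimes S(Y)$, and the general fiber for $A\times Y$ is the product of $A$ with the general fiber for $Y$. Hence $Y$ is integrable with abelian fibers, and $S(Y)$ is polynomial by b). Let $W$ and $N$ now refer to $Y$, and put $\Delta:=\frac1NW$. By Propositions \ref{klt} and \ref{big}, the pair $(Y,\Delta)$ is klt, $N(K_Y+\Delta)\sim 0$, and $\Delta$ is big. Writing $\Delta$ as an ample plus an effective class, we see that $Y$ is log Fano.

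The log discrepancies of $(Y,\Delta)$ are at least $1/N$, and $N$ is bounded in terms of $n$ by \ref{degrees}. By \cite[Corollary 1.2]{Bi}, for fixed $\epsilon>0$ the projective varieties of given dimension which carry an $\epsilon$-lc pair with $K+\Delta\sim_{\mathbb{R}}0$ and $\Delta$ big form a bounded family. This finishes the proof of the Theorem.\qed

\end{document}
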